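# Global well-posedness of the Korteweg–de Vries equation for rough stationary random initial conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use Darboux transformations at complex energies to construct the Korteweg–de Vries flow on the line for every stationary random initial condition whose local $H^s$ norm has a finite second moment for some $s>-1$. We assume no boundedness, no independence and no invariance of the law in time. The flow is global, has the group property, and is the unique continuous extension of the smooth periodic flow. We then deduce well-posedness in $L^2$ for quasi-periodic data, convergence of periodic white noise solutions as the period grows, and a universal limit for rapidly oscillating data.

## 1. Introduction

This work concerns the Korteweg–de Vries (KdV) equation
$$\partial_tq=-q'''+6qq',\qquad x\in\mathbb R,\tag{1}$$
with a random initial condition whose law is invariant under translations. The equation describes long waves in shallow water, and stationary data are the usual model of an extended random wave field. Such data do not decay, their conserved integrals are infinite, and they may contain arbitrarily fast solitons.

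Our only quantitative assumption is that, for some $\gamma>0$,
$$\mathbb E\Big|\int_0^hq\,dx\Big|^2\le A_0h^{2\gamma},\qquad 0<h\le1.$$
This amounts to a finite second moment in $H^s_{\rm loc}$ for some $s>-1$. It holds for every stationary process of finite variance, for Lévy noises of finite variance, and for fractional Gaussian noise of any Hurst index. The exponent $-1$ is already the threshold for periodic data: (1) is well-posed in $H^{-1}$ [7, 9] and ill-posed below it [15].

To our knowledge, global solutions for general stationary data were known only under assumptions of smoothness and pointwise bounds. Kotani [11] treats ergodic potentials with sufficiently many bounded derivatives, and [10] extends his flow to a class of potentials bounded only from above. Wang [19] treats arbitrary data with sufficiently many bounded derivatives. For quasi-periodic data of low regularity there are local results [17, 18].

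Rough data have been handled for particular invariant measures. Killip, Murphy and Vişan [8] constructed the dynamics for white noise; see also [5]. These constructions use the invariance to obtain estimates at later times. Even for white noise, the infinite volume limit of the periodic KdV flow is described in [8] as out of reach, because the transport of norm in space could not be controlled.

We approximate the flow by a long composition of Darboux transformations. Each of them is explicit and continuous in $H^{-1}_{\rm loc}$. Two such approximations have unitarily equivalent Schrödinger operators, and the main step is to show that this unitary equivalence moves low energy states only by a short distance. Only conserved first moments enter the estimate.

Several ingredients come from earlier work. The use of approximate isospectral flows, compared through the diagonal Green function, is due to Killip and Vişan [9]. Complex energies were used for this purpose in [8], and high order combinations of approximate flows in [19]. The interpretation of Darboux transformations as discrete time steps is classical [14], and rational approximations of the flow also appear in [11].

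Section 2 treats smooth periodic potentials. The main result, Theorem 3.2, is presented in Section 3, and its central estimate is proved in Section 4. Section 5 contains the applications, and the last section discusses what remains open.

## 2. Darboux transformations and the deterministic problem

In this section $q$ is real, smooth and periodic. We write $L=-\partial^2+q$ on $L^2(\mathbb R)$ and $R(\zeta)=(L-\zeta)^{-1}$. The average over a period is $\langle\cdot\rangle$, and $\|\cdot\|_2$ is the Hilbert–Schmidt norm.

### 2.1. Weyl functions

Let $Q=\{k=a+ib:\ a>0,\ b\ne0\}$. For $k\in Q$, let $\psi(x;k)$ be a nonzero solution of $L\psi=k^2\psi$ that is square integrable at $+\infty$ if $b>0$, and at $-\infty$ if $b<0$. Let $W(x;k)$ be the integral of $|\psi|^2$ over the half-line from $x$ to that end. Then $\operatorname{Im}(\bar\psi\psi')=2a|b|W$, so $\psi$ has no zeros.

The function $m(k)=\psi'/\psi$ is analytic in $k$. It is the only periodic solution of $m'+m^2=q-k^2$ with positive imaginary part. Set
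$$\mu=m-ik,\qquad y=\frac{\operatorname{Im}m}{a},\qquad \mathcal E=y+\frac1y-2=\frac{(y-1)^2}{y}.$$
We have
$$q=\mu'+2ik\mu+\mu^2,\qquad(\log y)'=-2b\Big(\frac1y-1\Big)-2\operatorname{Re}\mu,\qquad W=\frac{|\psi|^2y}{2|b|}.\tag{2}$$
Averaging the second identity gives
$$\langle\mathcal E(k)\rangle=-\frac{\operatorname{Re}\big(k\langle\mu(k)\rangle\big)}{ab}.\tag{3}$$
Thus $\langle\mathcal E\rangle$ is determined by the Floquet exponent $\langle m\rangle$ (see [6]), which is conserved by (1).

We recall the classical expansion
$$\mu=\frac q{2ik}-\frac{q'}{(2ik)^2}+\frac{q''-q^2}{(2ik)^3}+O(|k|^{-4}).\tag{4}$$
It holds as $k\to\infty$ in closed subsectors of $Q$, in every $C^r$ norm, uniformly on bounded subsets of $C^\infty$. The coefficients of the full expansion of $\langle\mu\rangle$ are the KdV integrals, which control all Sobolev norms [13]. Hence the potentials with a given period and a given function $\langle m\rangle$ form a bounded subset of $C^\infty$.

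For $b>0$, let $g$ be the diagonal of the kernel of $R(k^2)$. For every bounded interval $I$,
$$g=\frac1{\overline{m(\bar k)}-m(k)},\qquad|g|\le\frac1{ay},\qquad m=\frac{g'-1}{2g},\qquad\|\mathbf 1_IR(k^2)\|_2^2=\int_I\frac{\operatorname{Im}g}{2ab}\,dx.\tag{5}$$

### 2.2. Darboux steps

Let $\arg p=\pm\pi/4$. The *step* with parameter $p$ is the map
$$\tilde q=\mathcal T_pq=q+2\rho',\qquad\rho=\frac{2\operatorname{Im}p}{y(p)}.$$
A tilde marks the objects associated with $\tilde q$. The next lemma is a case of the commutation method of Crum and Deift [2, 3].

**Lemma 2.1.** *Let $D=L-p^2-\rho\,(\partial-m(p))$.*

(a) *$D$ has real coefficients, $DL=\tilde LD$, and $D^*D=L^2+|p|^4$.*

(b) *$\mathcal T_{\bar p}\tilde q=q$, and the operator of this inverse step is $D^*$.*

(c) *For $k\in Q\setminus\{p,\bar p\}$, the function $D\psi=N\psi$ is a Weyl solution for $\tilde q$, where*
$$N=k^2-\bar p^2-\rho\,\big(m(k)-\overline{m(p)}\big).\tag{6}$$
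*Moreover, $\langle\tilde m\rangle=\langle m\rangle$ on $Q$.*

*Proof.* The coefficients are real because $\rho\operatorname{Im}m(p)=\operatorname{Im}p^2$. Write $m=m(p)$, $\hat m=m+\rho$ and $L_1=L-2m'$. Then
$$L-p^2=-(\partial+m)(\partial-m),\qquad L_1-p^2=-(\partial-m)(\partial+m).$$
The function $(\partial-m)\overline{\psi(p)}$ solves $L_1f=\bar p^2f$. It is a multiple of $y(p)\overline{\psi(p)}$, so by (2) its logarithmic derivative is $-\hat m$. Therefore
$$L_1-\bar p^2=-(\partial-\hat m)(\partial+\hat m),\qquad\tilde L-\bar p^2=-(\partial+\hat m)(\partial-\hat m).$$
Since $D=-(\partial+\hat m)(\partial-m)$ and $D^*=-(\partial+m)(\partial-\hat m)$, we obtain (a). The last factorization and $\operatorname{Im}\hat m>0$ give $\tilde m(\bar p)=\hat m$. The inverse step thus has coefficient $-\rho$, which proves (b).

Formula (6) follows by conjugating the coefficients of $D$. The function $N\psi$ has the Floquet multiplier of $\psi$ and is nonzero by (a), so it is a Weyl solution. In particular $N$ has no zeros, and $\tilde m(k)-m(k)=N'/N$. The winding number of $N$ over a period is locally constant in $k$, and it vanishes for large $k$ in both quadrants. This proves (c). ∎

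Put $\beta_p(\zeta)=(\zeta^2+|p|^4)^{1/2}$, positive on $\mathbb R$ and analytic off $\pm i[|p|^2,\infty)$. By (a) and (b), the operator $U_p=D\beta_p(L)^{-1}$ is unitary, and $U_pL=\tilde LU_p$.

### 2.3. A discrete approximation of the flow

Fix $\gamma\in(0,1]$ and an integer $P\ge1+6/\gamma$. By the Vandermonde determinant there are integers $n_1,\dots,n_P$ such that $\sum_jn_jj^{-l}$ is positive for $l=3$ and zero for all other odd $l$ with $0<l<2P$.

For $\kappa\ge2$, the *block* $B_\kappa$ is the composition of the maps $(\mathcal T_{j\kappa e^{i\pi/4}})^{n_j}$, $j=1,\dots,P$. Negative powers are defined by Lemma 2.1(b). Summing over the steps of a block,
$$\sum\operatorname{Im}p^{-l}=0\quad(l\text{ odd},\ l<2P,\ l\ne3),\qquad\sum\operatorname{Im}p^{-3}=-6\tau_\kappa,\tag{7}$$
where $\tau_\kappa$ is a positive constant times $\kappa^{-3}$. Define
$$\Phi^\kappa_t=B_\kappa^{\lfloor t/\tau_\kappa\rfloor},\qquad\alpha_p=-2\operatorname{Im}p^{-1}.$$
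Let $\Phi_t$ be the solution map of (1) on smooth periodic functions.

**Lemma 2.2.** *For fixed $q$ and $t$, $\Phi_t^\kappa q\to\Phi_tq$ in $L^2_{\rm loc}$ as $\kappa\to\infty$.*

*Proof.* All potentials obtained from $q$ by steps and by (1) lie in one bounded subset of $C^\infty$. With $\alpha=\alpha_p$, expansion (4) gives, uniformly on this set and in every $C^r$ norm,
$$\mathcal T_pq=q+\alpha q'+\frac{\alpha^2}2q''+\frac{\alpha^3}8(q'''+2qq')+O(\alpha^4).$$
Up to $O(\alpha^4)$, this is the translate by $\alpha$ of $q+\frac{\alpha^3}{24}(-q'''+6qq')$. Also $\alpha^3/24=-\frac16\operatorname{Im}p^{-3}$. Steps commute with translations, so (7) yields $B_\kappa^{\pm1}q=\Phi_{\pm\tau_\kappa}q+O(\kappa^{-4})$.

By the energy inequality, $\Phi_t$ is Lipschitz on our bounded set for the $L^2$ norm over a period, with constant $e^{C|t|}$. Summing $O(\kappa^3)$ errors gives a total error $O(\kappa^{-1})$. ∎

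## 3. The flow for stationary initial conditions

This section extends $\Phi_t$ to stationary random data. Let $\mathcal X$ be the space of real distributions in $H^{-1}_{\rm loc}(\mathbb R)$, with a complete metric $\mathrm d\le1$. Each $q\in\mathcal X$ has a unique primitive $\sigma\in L^2_{\rm loc}$ with $\int_0^1\sigma=0$. Convergence in $\mathcal X$ is convergence of these primitives in $L^2_{\rm loc}$.

A random element of $\mathcal X$ is *stationary* if its law is invariant under translations. For a stationary field $f$, we write $\mathbb Ef$ for its mean value at a point.

**Hypothesis 3.1.** *The random potential $q$ is stationary, and*
$$\mathbb E\int_0^1|\sigma(x+h)-\sigma(x)|^2dx\le A_0h^{2\gamma},\qquad0<h\le1.$$

We place these data in a larger class that is visibly conserved. Let $\vartheta=\pi/(8P+8)$ and
$$S=\Big\{|k|\ge1,\ \frac\vartheta8\le|\arg k|\le\frac\pi2-\frac\vartheta8\Big\},\qquad S'=\Big\{|k|\ge2,\ \frac\vartheta4\le|\arg k|\le\frac\pi2-\frac\vartheta4\Big\}.$$
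We write $q\in\mathcal P_A$ if $q$ is stationary, smooth and periodic with a deterministic period, and
$$\mathbb E\,\mathcal E(k)\le A|k|^{-2-2\gamma},\qquad k\in S.\tag{8}$$
By (3) and Lemma 2.1(c), the class $\mathcal P_A$ is preserved by all steps and by $\Phi_t$. We write $q\in\mathcal C_A$ if $q$ is a limit in law of elements of $\mathcal P_A$, with arbitrary periods. The class $\mathcal C_A$ is closed under convergence in law, and its elements are stationary.

**Theorem 3.2.** *Every $q$ satisfying Hypothesis 3.1 belongs to $\mathcal C_A$ with $A=C(\gamma)A_0$. The smooth periodic solution map extends to a Borel map $(t,q)\mapsto\Phi_tq$ from $\mathbb R\times\mathcal X$ to $\mathcal X$, which commutes with translations and has the following properties for all $A,T>0$.*

(i) *If $q\in\mathcal C_A$, then $\Phi_tq\in\mathcal C_A$, and $t\mapsto\Phi_tq$ is continuous in probability. For each $s,t\in\mathbb R$, $\Phi_t\Phi_sq=\Phi_{t+s}q$ almost surely, and $\Phi_0q=q$.*

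(ii) *If $q_n\in\mathcal C_A$ and $q_n\to q$ in probability, then*
$$\sup_{|t|\le T}\mathbb E\,\mathrm d(\Phi_tq_n,\Phi_tq)\to0.$$
*If $q_n\to q$ only in law, the processes $(\Phi_tq_n)_t$ converge to $(\Phi_tq)_t$ in finite-dimensional distributions.*

Property (ii) determines the joint law of $(q,\Phi_tq)$ from classical periodic solutions. The extension is therefore almost surely unique for each $q\in\mathcal C_A$ and each $t$.

From now on, constants $c,C>0$ may depend on $\gamma,A,T$ and on a fixed interval $I$ and point $k_0$. They never depend on the period. We need three lemmas, which are proved in the Appendix. Put
$$Z(k)=\frac{|\mu(k)|}{|k|}+\Big|\frac1{y(k)}-1\Big|,\qquad\Lambda(z)=\min(z,z^2).$$

**Lemma 3.3.** *Under Hypothesis 3.1 there are, on an extended probability space, $q_n\in\mathcal P_{C(\gamma)A_0}$ that converge to $q$ in probability. If $\mathbb Eq^2<\infty$, they satisfy $\mathbb Eq_n^2\le\mathbb Eq^2$.*

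**Lemma 3.4.** *The class $\mathcal P_A$ is tight in $\mathcal X$. For $q\in\mathcal P_A$ and $k\in S'$,*
$$\mathbb E\Lambda(Z(k))\le C|k|^{-2-2\gamma},\qquad\mathbb EZ(k)+\mathbb E|\log y(k)|\le C|k|^{-1-\gamma}.\tag{9}$$

**Lemma 3.5.** *There is a translation invariant Borel set $\mathcal X_0\subset\mathcal X$ that has probability one for every stationary law and has the following property. The functions $m-\sigma$, $y$ and $g$ extend to $q\in\mathcal X_0$. They are analytic in $k$, continuous in $x$, and depend continuously on $q\in\mathcal X_0$, locally uniformly in $x$. The identities $m=(g'-1)/2g$ and $q=m'+m^2+k^2$ persist.*

We define $\mathcal T_p$ on $\mathcal X_0$ by its formula, and as the identity elsewhere. By Lemma 3.5 and induction, if stationary potentials $q_n$ converge almost surely to $q$, then so do their images under any fixed composition of steps.

For a bounded interval $I$ and $k_0\in S'$ with $\operatorname{Im}k_0>0$, define
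$$J(q)=\Big(\int_I\frac{\operatorname{Im}g(x;k_0)}{\operatorname{Im}k_0^2}\,dx\Big)^{1/2}.$$
The next estimate is proved in Section 4.

**Proposition 3.6.** *For $q\in\mathcal P_A$ and $|t|\le T$,*
$$\mathbb E\big[\,|J(\Phi_t^{2\kappa}q)-J(\Phi_t^\kappa q)|\wedge1\big]\le C\kappa^{-\gamma/10}.$$

*Proof of Theorem 3.2.* The first assertion follows from Lemma 3.3. We prove the rest in three steps, with $\kappa$ running through the powers of 2.

*Step 1 (Uniform approximation on $\mathcal P_A$).* We claim that
$$\delta_{A,T}(\kappa):=\sup_{q\in\mathcal P_A,\ |t|\le T}\mathbb E\,\mathrm d(\Phi_t^\kappa q,\Phi_tq)\to0.\tag{10}$$
Summing Proposition 3.6 over $\kappa,2\kappa,4\kappa,\dots$ and using Lemma 2.2, we get
$$\mathbb E\big[\,|J(\Phi_tq)-J(\Phi_t^\kappa q)|\wedge1\big]\le C\kappa^{-\gamma/10}.\tag{11}$$
Take any $\kappa_n\to\infty$, $q_n\in\mathcal P_A$ and $|t_n|\le T$. By Lemma 3.4, a subsequence of $(\Phi_{t_n}^{\kappa_n}q_n,\Phi_{t_n}q_n)$ converges in law to a pair $(u,v)$ of stationary potentials. It suffices to show that $u=v$.

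By (11) and Lemma 3.5, almost surely $J(u)=J(v)$ for all rational intervals and a countable dense set of points $k_0$. Hence $g_u(x;k)-g_v(x;k)$ is real on the upper half of $S'$. Being analytic, it does not depend on $k$. By (5), (9) and Fatou's lemma, its absolute value has mean at most $C/|k|$, so it vanishes. Since $g$ determines the potential, $u=v$.

*Step 2 (Definition of the flow).* Let $q\in\mathcal C_A$. By Skorokhod's representation we may assume that $q$ is the almost sure limit of elements of $\mathcal P_A$. Continuity of the steps then gives, for $|t|\le T$,
$$\mathbb E\,\mathrm d(\Phi_t^\kappa q,\Phi_t^{\kappa'}q)\le\delta_{A,T}(\kappa)+\delta_{A,T}(\kappa').$$
Choose $\kappa_j\to\infty$ with $\delta_{j,j}(\kappa_j)\le2^{-j}$. On $\mathcal X$, define $\Phi_tq=\lim_j\Phi_t^{\kappa_j}q$ when the limit exists, and $\Phi_tq=0$ otherwise. This map is Borel and commutes with translations, and $\Phi_0$ is the identity. It extends the periodic flow by Lemma 2.2. For $q\in\mathcal C_A$ and $|t|\le T$, the limit exists almost surely and
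$$\mathbb E\,\mathrm d(\Phi_t^\kappa q,\Phi_tq)\le\delta_{A,T}(\kappa).\tag{12}$$

*Step 3 (Properties).* For fixed $\kappa$, only finitely many maps $\Phi_t^\kappa$ occur when $|t|\le T$. Their continuity and (12) prove (ii) for convergence in probability. Skorokhod's representation gives the statement in law.

If $q_n\in\mathcal P_A$ converges to $q$, then $\Phi_sq_n\in\mathcal P_A$ converges to $\Phi_sq$. Thus $\Phi_sq\in\mathcal C_A$, and (ii) lets us pass to the limit in $\Phi_t\Phi_sq_n=\Phi_{t+s}q_n$. Finally, $\Phi_h^\kappa$ is the identity for $0\le h<\tau_\kappa$. Applying (12) to $\Phi_tq$ proves continuity in time. ∎

## 4. Comparison of two approximations

This section proves Proposition 3.6. We first study the effect of one step on a Weyl solution. For $q=0$, the factor (6) equals
$$N_0=(k+\bar p)(k-p).$$
In general, the deviation from $N_0$ consists of a linear term that cancels within a block, a derivative, and a quadratic error.

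**Lemma 4.1.** *Let $k\in S'$ with $|k|\le|p|/2$, and let $Z=Z(k)+Z(p)+\tilde Z(k)+\tilde Z(\bar p)$. Then $\log|N/N_0|=O(Z)$, and there is a smooth function $F=O(Z)$ such that*
$$\log|N/N_0|=\alpha_p\operatorname{Re}\mu(k)+|p|^{-1}F'+O(\Lambda(Z)).\tag{13}$$

*Proof.* Put $\Delta=m(k)-\overline{m(p)}$, $\Delta_0=i(k+\bar p)$ and $\rho_0=2\operatorname{Im}p$. We have $|\Delta_0|\asymp|p|$, $|N_0|\asymp|p|^2$, and
$$|\Delta-\Delta_0|+|\rho-\rho_0|\le C|p|Z,\qquad\operatorname{Im}\Delta\ge\frac{c|p|}{1+Z}.\tag{14}$$
Hence $|N/N_0|\le C(1+Z)^2$. The same bound holds for the inverse step. By Lemma 2.1, the product of the two factors is $k^4+|p|^4$ for every potential, so also $|N_0/N|\le C(1+Z)^2$.

We use these bounds when $Z\ge c$, and Taylor's formula when $Z<c$. This gives
$$\log|N/N_0|=-\operatorname{Re}\frac{\rho_0(\Delta-\Delta_0)+\Delta_0(\rho-\rho_0)}{N_0}+O(\Lambda(Z)),\tag{15}$$
and in particular the first claim.

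Write $f\equiv0$ if $f=F'+O(|p|\Lambda(Z))$ for some $F=O(Z)$. By (14), distinguishing the same two cases,
$$\log\Delta-\log\Delta_0=O(Z),\qquad\frac1\Delta=\frac1{\Delta_0}-\frac{\Delta-\Delta_0}{\Delta_0^2}+O\Big(\frac{\Lambda(Z)}{|p|}\Big),$$
where the logarithm is the principal one. The Riccati equations give
$$(\log\Delta)'=-\frac{k^2-\bar p^2}\Delta-m(k)-\overline{m(p)}=-2\,\frac{k\mu(k)+\bar p\,\overline{\mu(p)}}{k+\bar p}+O(|p|\Lambda(Z)).$$
Therefore $\overline{\mu(p)}\equiv-(k/\bar p)\mu(k)$. The same computation is valid with $k$ replaced by $p$. Combining the two relations, we get $\mu(p)\equiv(k/p)\mu(k)$.

By (2), $\rho-\rho_0=-2\operatorname{Re}\mu(p)-(\log y(p))'$, and $\log y(p)=O(Z)$. Consequently
$$\Delta-\Delta_0\equiv\Big(1+\frac k{\bar p}\Big)\mu(k),\qquad\rho-\rho_0\equiv i\alpha_pk\,\mu(k).$$
Since $\rho_0=\alpha_p|p|^2$, the numerator in (15) is $\equiv-\alpha_pN_0\mu(k)$ after division of both sides by $|p|$. This proves (13). ∎

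*Proof of Proposition 3.6.* We may assume that $\kappa$ is large. Put $u=\Phi_t^\kappa q$ and $v=\Phi_t^{2\kappa}q$. Then
$$v=B_{2\kappa}^{n'}B_\kappa^{-n}u,\qquad|n'\tau_{2\kappa}-n\tau_\kappa|\le\tau_\kappa.$$
This composition has at most $C\kappa^3$ steps, all with $\kappa\le|p|\le2P\kappa$. Every intermediate potential belongs to $\mathcal P_A$. From now on, objects without a tilde refer to $u$ and objects with a tilde refer to $v$.

Let $\mathbf D$, $\boldsymbol\beta$ and $U$ be the ordered products of the operators $D$, the functions $\beta_p$ and the unitaries $U_p$ of all steps. Then $UL=\tilde LU$, and $U=\mathbf D\boldsymbol\beta(L)^{-1}$ on $H^\infty(\mathbb R)$. The differential operator $\mathbf D$ has high order, but it is local. Set
$$K=\kappa^{1-3/(2P+1)},\qquad M=K^{1-\gamma/2},\qquad\ell=K^{-\gamma/4}.$$
The choice of $P$ gives $\kappa\le K^{1+\gamma/4}$. We will show that
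$$V=U\chi(L),\qquad\chi(\zeta)=\exp\big(-(\zeta/K^2)^{2P+2}\big),$$
transports almost nothing across a given interval of length $\ell$.

Let $\Gamma$ be the positively oriented boundary of the domain
$$\{|\zeta|<K^2\}\cup\{|\arg\zeta|<\vartheta\}\cup\{|\arg(-\zeta)|<\vartheta\}.$$
Let $\Gamma^*$ be the union of the discs with centers $\zeta\in\Gamma$ and radii $|\zeta|\sin(\vartheta/2)$. Write $w=|\zeta|/K^2$. All $\beta_p$ are analytic and nonzero in the domain and on $\Gamma^*$. On $\Gamma^*$ we have
$$k=\sqrt\zeta\in S',\qquad w\ge\tfrac12,\qquad|\beta_p(\zeta)|\ge c(|\zeta|+\kappa^2).$$
On $\Gamma$, since $(2P+2)\vartheta=\pi/4$,
$$|\chi(\zeta)|\le C\exp(-w^{2P+2}/2).\tag{16}$$

*Step 1 (Growth of the Weyl solutions).* For $\zeta=k^2\in\Gamma^*$, normalize $\psi(0)=1$ and put $\tilde\psi=\mathbf D\psi/\boldsymbol\beta(\zeta)$. Then
$$\Theta:=\log|\tilde\psi/\psi|=\sum_{\rm steps}\log|N/\beta_p|.$$
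We claim that
$$\mathbb E\,\Theta(0)_+\le C\big(Mw^{-1/2}+w^{P+1/2}\big).\tag{17}$$
Note that $\kappa^3(|k|/\kappa)^{2P+1}=w^{P+1/2}$.

Suppose first that $|k|>\kappa/2$. By (6), each step satisfies $|N/\beta_p|\le C(1+Z(k)+Z(p))^2$. So (9) gives $\mathbb E\Theta(0)_+\le C\kappa^3\le Cw^{P+1/2}$.

Suppose now that $|k|\le\kappa/2$. For the zero potential,
$$\log|N_0/\beta_p|=\frac12\log\Big|\frac{(1+k/\bar p)(1-k/p)}{(1-k/\bar p)(1+k/p)}\Big|=\sum_{l\ \rm odd}\frac2l\operatorname{Im}(k^l)\operatorname{Im}(p^{-l}).$$
By (7), the sum of these terms over all steps is
$$-4(n'\tau_{2\kappa}-n\tau_\kappa)\operatorname{Im}k^3+O(w^{P+1/2})=O(w^{P+1/2}).$$

Take $\varphi\in C_c^\infty(0,1)$, nonnegative with integral one, and integrate (13) against $\varphi$. We integrate the derivative by parts and use (9). The last two terms of (13), summed over all steps, then have mean absolute value at most
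$$C\big(\kappa^2|k|^{-1-\gamma}+\kappa^3|k|^{-2-2\gamma}\big)\le CMw^{-1/2}.\tag{18}$$

It remains to treat the terms $\alpha_p\int\varphi\operatorname{Re}\mu$. One step changes $\int\varphi\operatorname{Re}\mu$ by $-\int\varphi'\log|N/N_0|$, which has mean absolute value $O(|k|^{-1-\gamma})$. In a block or an inverse block, $\sum\alpha_p=0$ and $|\alpha_p|\le C/\kappa$. Each block therefore contributes $O(\kappa^{-1}|k|^{-1-\gamma})$ in mean, and the total is again bounded by (18).

We have shown that $\mathbb E|\int\varphi\Theta|$ obeys the bound in (17). Finally, $\Theta'=\operatorname{Re}(\tilde\mu-\mu)$, so $\mathbb E|\Theta(0)-\int\varphi\Theta|\le C$ by (9). This proves (17).

*Step 2 (Locality of $V$).* Let $\zeta=k^2\in\Gamma^*$ with $b>0$. If $f$ is supported in $(-\infty,0]$, then $R(\zeta)f=\lambda(f)\psi$ on $(0,\infty)$, where the linear functional $\lambda$ satisfies
$$|\lambda(f)|\,W(0)^{1/2}\le\|R(\zeta)f\|\le\|f\|.$$
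Define $G(\zeta)f=\lambda(\mathbf 1_{x<0}f)\,\mathbf 1_{x>\ell}\tilde\psi$. This rank one operator is analytic in $\zeta$. We extend it to the lower half of $\Gamma^*$ by complex conjugation.

Apply Cauchy's formula to $(\chi/\boldsymbol\beta)(L)$ and pair the result with $\mathbf D^*h$, where $h\in C_c^\infty(\ell,\infty)$. Since $\mathbf D$ is local and real, we obtain
$$\mathbf 1_{x>\ell}V\mathbf 1_{x<0}=-\frac1{2\pi i}\int_\Gamma\chi(\zeta)G(\zeta)\,d\zeta\tag{19}$$
in the weak sense.

By the last identity in (2),
$$\log\|G(\zeta)\|_2\le\frac12\log\frac{\tilde W(\ell)}{W(0)}=-b\ell+\Theta(0)+\int_0^\ell\operatorname{Re}\tilde\mu\,dx+\frac12\log\frac{\tilde y(\ell)}{y(0)}.$$
Here $b\ge cK$. By (9) and (17), the right side is at most $-cK\ell+\Xi(\zeta)$, where $\Xi\ge0$ and $\mathbb E\Xi\le C(Mw^{-1/2}+w^{P+1/2})$. It follows that
$$\Xi^*=\int_{\Gamma^*\cap\{\operatorname{Im}\zeta>0\}}\frac{\Xi(\zeta)}{M+w^{P+1}}\frac{d^2\zeta}{|\zeta|^2}\qquad\text{satisfies}\qquad\mathbb E\Xi^*\le C\int_{1/2}^\infty\frac{dw}{w^{3/2}}\le C.$$

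The function $\log\|G\|_2$ is subharmonic. Averaging it over the discs that form $\Gamma^*$ gives, for all $\zeta\in\Gamma$ at once,
$$\log\|G(\zeta)\|_2\le-cK\ell+C\,\Xi^*(M+w^{P+1}).$$
On the event $\Xi^*\le K^{\gamma/8}$, the right side is at most
$$-cK^{1-\gamma/4}+CK^{1-3\gamma/8}+CK^{\gamma/4}+w^{2P+2}/4.$$
For large $K$ the first term dominates the next two, and the last term is absorbed by (16). On this event the integral (19) thus has Hilbert–Schmidt norm at most $CK^2\exp(-cK^{1-\gamma/4})$. By Markov's inequality,
$$\mathbb P\big(\|\mathbf 1_{x>\ell}V\mathbf 1_{x<0}\|_2>K^{-1}\big)\le CK^{-\gamma/8}.\tag{20}$$
Estimate (17) also holds for $b<0$. The same argument with the solutions that decay at $-\infty$ proves (20) for $\mathbf 1_{x<-\ell}V\mathbf 1_{x>0}$. By stationarity, the origin can be replaced by any fixed point.

*Step 3 (Comparison of the Green functions).* Let $R$ and $\tilde R$ be the resolvents at $k_0^2$, so that $J(u)=\|\mathbf 1_IR\|_2$ and $J(v)=\|\mathbf 1_I\tilde R\|_2$. Remove from $I$ a piece of length $\ell$ at each end, and call the result $I_0$. We have $\|V\|\le1$ and
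$$\tilde RU=VR+(1-\chi(\tilde L))\tilde RU.$$
Hence
$$J(v)\le J(u)+\|\mathbf 1_{I_0}V\mathbf 1_{\mathbb R\setminus I}\|_2\|R\|+\|\mathbf 1_{I\setminus I_0}\tilde R\|_2+\|\mathbf 1_I(1-\chi(\tilde L))\tilde R\|_2.\tag{21}$$
By Step 2, the second term is at most $C/K$ outside an event of probability $CK^{-\gamma/8}$.

For $k\in S'$ with $b>0$ and any interval $I'$, formulas (5) and (9) give
$$\mathbb E\|\mathbf 1_{I'}(\tilde L-k^2)^{-1}\|_2^2\le C|I'||k|^{-3}.$$
So the third term of (21) has mean at most $C\ell^{1/2}$. For real $E$,
$$\frac{|1-\chi(E)|}{|E-k_0^2|}\le\frac C{|E-iK^2|},$$
so the fourth term has mean at most $CK^{-3/2}$. Altogether,
$$\mathbb E[(J(v)-J(u))_+\wedge1]\le CK^{-\gamma/8}.$$
The inverse composition leads from $v$ to $u$ and has the same properties, so $u$ and $v$ can be exchanged. Since $K\ge\kappa^{4/5}$, the proposition follows. ∎

## 5. Applications

### 5.1. Initial conditions of finite variance

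A stationary potential with $\mathbb Eq^2<\infty$ satisfies Hypothesis 3.1 with $A_0=\mathbb Eq^2$. For such data the nonlinearity in (1) has its usual meaning. We write $\|q\|_*^2=\mathbb E\int_0^1q^2dx$.

**Proposition 5.1.** *Let $q$ be stationary with $\|q\|_*<\infty$, and let $u(t)=\Phi_tq$.*

(a) *$\|u(t)\|_*=\|q\|_*$ for all $t$. Almost surely, $u\in L^2_{\rm loc}(\mathbb R^2)$ solves (1) in the sense of distributions.*

(b) *If $q_n$ are stationary, $\|q_n-q\|_*\to0$ and $t_n\to t$, then $\|\Phi_{t_n}q_n-\Phi_tq\|_*\to0$.*

(c) *Let $v$ be a smooth solution of (1) with $v(0)=q$, whose law is invariant under translations in $x$. Suppose that $v,v',v'',v'''$ are bounded by deterministic constants on bounded time intervals. Then $v(t)=u(t)$ almost surely for each $t$.*

*Proof.* Take $q_n$ from Lemma 3.3. The periodic flow conserves the $L^2$ norm, so Theorem 3.2(ii) and lower semicontinuity give $\|\Phi_tq\|_*\le\|q\|_*$. Applying this inequality to $\Phi_tq$ with time $-t$ gives equality.

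For every bounded interval $I$, the sequence $\Phi_tq_n$ converges weakly in $L^2(\Omega\times I)$, and its norms do not exceed that of the limit. It therefore converges strongly. Bounded convergence in $t$ lets us pass to the limit in the weak form of (1), which proves (a). The same argument, using convergence of the norms, proves (b).

For (c), note that $u$ and $v$ are jointly stationary. Test the equation for $u$ with $v$ times smooth cutoffs in $t$ and $x$, and take expectations. Terms with a derivative of the spatial cutoff vanish by stationarity. Using $\mathbb E[v^2v']=0$, we find
$$\frac d{dt}\mathbb E[uv]=\mathbb E[6uvv'-3u^2v']=-3\,\mathbb E[v'(u-v)^2].$$
Both $\mathbb Eu^2$ and $\mathbb Ev^2$ are constant, and $\mathbb E(u-v)^2$ is continuous in $t$ by (b). Gronwall's inequality gives $u=v$. ∎

**Corollary 5.2.** *Let $\omega\in\mathbb R^d$ be arbitrary. There is a one-parameter group of norm-preserving maps $F\mapsto F_t$ on real $L^2(\mathbb T^d)$, jointly continuous in $(t,F)$, such that $F_t(\theta+\omega x)$ solves (1) in the sense of distributions for almost every $\theta$.*

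*Proof.* Let $\theta$ be uniform on $\mathbb T^d$ and $q_\theta(x)=F(\theta+\omega x)$. Put $F_t(\theta)=\lim_nn\int_0^{1/n}\Phi_tq_\theta\,dx$. Since $\Phi_t$ commutes with translations, the limit exists almost everywhere and $\Phi_tq_\theta=F_t(\theta+\omega\,\cdot)$. Apply Theorem 3.2(i) and Proposition 5.1. ∎

Thus quasi-periodicity in space persists in the mean square sense for all time. Almost periodicity in the uniform sense can be lost [1].

### 5.2. White noise and rapidly oscillating initial conditions

Let $\mathsf B$ be a two-sided Brownian motion, and take $\gamma=1/2$.

**Corollary 5.3.** (a) *Let $q_n$ be the $2n$-periodic extension of the white noise $\mathsf B'$ on $[-n,n]$. For each $t$, the periodic $H^{-1}$ solutions of [7] with data $q_n$ converge in probability in $\mathcal X$ to $\Phi_t\mathsf B'$. The limit is again a white noise.*

(b) *Let $\nu$ be a centered stationary process with finite variance and integrable covariance function. Put $q^\varepsilon(x)=\varepsilon^{-1}\nu(x/\varepsilon^2)$. Suppose that $\int_0^xq^\varepsilon$ converges in law, locally uniformly, to $c_\nu\mathsf B(x)$. Then $(\Phi_tq^\varepsilon)_t$ converges to $(\Phi_t(c_\nu\mathsf B'))_t$ in finite-dimensional distributions.*

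*Proof.* (a) The $q_n$ are stationary, satisfy Hypothesis 3.1 with $A_0=1$, and converge to $\mathsf B'$. For fixed $n$, both $\Phi_tq_n$ and the solution of [7] are limits of the solutions with mollified data, so they agree. Theorem 3.2(ii) gives the convergence. Periodic white noise is invariant under (1) ([16]; [8], Theorem 3.4), which identifies the law of the limit.

(b) We have $\mathbb E|\int_0^hq^\varepsilon|^2\le h\int_{\mathbb R}|\mathbb E[\nu(0)\nu(x)]|\,dx$. Hypothesis 3.1 therefore holds uniformly in $\varepsilon$, and Theorem 3.2(ii) applies. ∎

## 6. Conclusion and comments

For stationary data, a second moment at any regularity above $H^{-1}$ determines a global KdV flow. Any approximation of the data that satisfies Hypothesis 3.1 uniformly leads to the same solution. For data of finite variance, this solution satisfies (1) in the usual weak sense. For rougher data, it is a solution in the sense of being the unique limit of smooth solutions.

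Three questions are not settled here. First, the endpoint $s=-1$ is not covered, since the order $P$ of the approximation grows as $\gamma\to0$. Second, we obtain continuity in time in probability, and not almost sure continuity of paths in $H^{-1}_{\rm loc}$. Third, for white noise the solutions of [8], which have continuous paths, are defined through a different family of approximate flows. We expect them to agree with $\Phi_t\mathsf B'$, but we have not proved it.

## Appendix: Technical lemmas

*Proof of Lemma 3.3.* *Step 1 (Smooth periodic data).* Let $q$ be smooth and periodic, and let $k\in S$, so that $a,|b|\asymp|k|$. The real periodic solution of $\xi'+|k|\xi=q$ is
$$\xi(x)=|k|\int_0^\infty e^{-|k|h}\big(\sigma(x)-\sigma(x-h)\big)\,dh.$$
Put $z=m-\xi$ and $r=(z-ik)/(z+ik)$. Since $\operatorname{Im}(z+ik)\ge a$, we have $|r|\le C$, and $\log(z+ik)$ is periodic. The Riccati equation becomes
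$$(\log(z+ik))'=-(z-ik)+f,\qquad r'=-2ikr+(1-r)f,$$
where
$$f=\frac{(|k|-2z)\xi-\xi^2}{z+ik}=\Big(\frac{|k|(1-r)}{2ik}-1-r\Big)\xi-\frac{1-r}{2ik}\,\xi^2.$$
Averaging $(|r|^2)'$ over a period gives
$$4|b|\langle|r|^2\rangle\le C\langle|r||\xi|\rangle+C|k|^{-1}\langle\xi^2\rangle.$$
Hence $\langle|r|^2\rangle\le C|k|^{-2}\langle\xi^2\rangle$. Averaging the equation for the logarithm now gives
$$\langle\mu\rangle=\langle f\rangle+\langle\xi\rangle=\frac{|k|\langle\xi\rangle}{2ik}+O\big(|k|^{-1}\langle\xi^2\rangle\big).$$
The first term does not contribute to (3), so $\langle\mathcal E\rangle\le C|k|^{-2}\langle\xi^2\rangle$.

If $q$ also satisfies Hypothesis 3.1, an increment of $\sigma$ over a distance $h>0$ has $L^2(\Omega)$ norm at most $2A_0^{1/2}\max(h^\gamma,h)$. Minkowski's inequality gives $\mathbb E\xi^2\le CA_0|k|^{-2\gamma}$. This proves (8) with $A=CA_0$.

*Step 2 (Approximation).* For general $q$, convolve with a nonnegative mollifier of width $1/n$. This preserves Hypothesis 3.1. Restrict the result to $[X_n-n,X_n)$, where $X_n$ is uniform on $[0,n]$ and independent of $q$, and extend it with period $n$. The extension is stationary. It satisfies Hypothesis 3.1 with $4A_0$, since an interval of length at most one is cut into at most two pieces.

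Mollify once more to obtain $q_n$. By Step 1, $q_n\in\mathcal P_{CA_0}$, and $q_n\to q$ in probability. None of the three operations increases $\mathbb Eq^2$. ∎

*Proof of Lemma 3.4.* *Step 1 (Moments).* For $k\in S'$, let $S_k$ be the set of $k'\in S$ in the quadrant of $k$ with $|k'|\ge|k|/2$. The function $\mu$ is analytic, has imaginary part $a(y-1)$, and tends to zero along the ray through $k$ by (4). We integrate the interior gradient estimate for harmonic functions along this ray and get
$$|\mu(k)|\le C\int_{S_k}|y(k')-1|\,\frac{d^2k'}{|k'|}.\tag{22}$$
For both signs, $\Lambda(|y^{\pm1}-1|)\le2\mathcal E$. Split the integrand in (22) according to whether $|y-1|>1$. By (8) and Minkowski's inequality, $|\mu(k)|/|k|\le f_1+f_2$ with $f_1,f_2\ge0$ and
$$\mathbb Ef_1+\mathbb Ef_2^2\le C|k|^{-2-2\gamma}.$$
This proves the first bound in (9). The second follows from $z\le\Lambda(z)+\Lambda(z)^{1/2}$ and $|\log y|\le CZ(k)$.

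*Step 2 (Tightness).* Fix a bounded interval $I$, and let $k_j=2^je^{i\pi/4}$. By (2) and (9),
$$\mathbb E\sup_I|\log y(k_j)|\le C\,\mathbb E\int_I\big(|\log y(k_j)|+|(\log y(k_j))'|\big)\,dx\le C2^{-j\gamma}.$$
Let $\Omega_n$ be the event that $y(k_j)\le2$ on $I$ for all $j\ge n$. Its probability is at least $1-C2^{-n\gamma}$.

On $\Omega_n$, Harnack's inequality for the positive harmonic function $k\mapsto\operatorname{Im}m(x;k)$ gives $y\le C$ on $I\times S_{k_n}$. So $(y-1)^2\le C\mathcal E$ there, and (22) yields
$$\mathbb E\big[\mathbf 1_{\Omega_n}\|\mu(k_n)\|_{L^2(I)}^2\big]\le C2^{-2n\gamma}.$$
Given $\eta>0$, we can thus choose $n$, uniformly on $\mathcal P_A$, so that $\|\mu(k_n)\|_{L^2(I)}\le\eta$ with probability at least $1-\eta$.

By (2), $q$ is then within distance $\eta$ in $H^{-1}(I)$ of $2ik_n\mu+\mu^2$, which lies in a fixed ball of $L^1(I)$. This ball is relatively compact in $H^{-1}(I)$. Since $\eta$ is arbitrary and $H^{-1}(I)$ is complete, the laws are tight in $H^{-1}(I)$. As $I$ is arbitrary, they are tight in $\mathcal X$. ∎

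*Proof of Lemma 3.5.* With $\psi^{[1]}=\psi'-\sigma\psi$, the equation $L\psi=\zeta\psi$ reads
$$\frac d{dx}\begin{pmatrix}\psi\\\psi^{[1]}\end{pmatrix}=\begin{pmatrix}\sigma&1\\-\sigma^2-\zeta&-\sigma\end{pmatrix}\begin{pmatrix}\psi\\\psi^{[1]}\end{pmatrix}.$$
The coefficients are locally integrable. The solutions therefore depend continuously on $\sigma\in L^2_{\rm loc}$, locally uniformly in $x$.

Weyl's alternative holds for this system [4]. If some solution at $\zeta=0$ is not square integrable at an end, then for every nonreal $\zeta$ the nested Weyl discs at that end shrink to a point. This point is analytic in $\zeta$ and determines the square integrable solution. Let $\mathcal X_0$ be the set of $q$ for which this limit point case occurs at both ends. It is a translation invariant $G_\delta$ set.

For $q\in\mathcal X_0$, put $m-\sigma=\psi^{[1]}/\psi$, and define $y$ and $g$ as in Section 2. The two stated identities follow from the system. The value of $m-\sigma$ at the origin lies in the Weyl disc of every finite interval extending from the origin toward the relevant end. Each such disc depends continuously on $\sigma$, and the discs of a given $q\in\mathcal X_0$ shrink to a point. This proves continuity in $q$ at the origin, and the system extends it to compact sets.

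Finally, let $q$ be stationary. Let $f_1,f_2$ be real solutions at $\zeta=0$ with Wronskian one, and let $\mathcal G_j>0$ be their Gram determinant in $L^2(j,j+1)$. It does not depend on the choice of the pair, so the $\mathcal G_j$ have a common law on $(0,\infty)$. Almost surely they do not tend to zero as $j\to+\infty$, and hence
$$\int_0^\infty(f_1^2+f_2^2)\,dx\ge2\sum_{j\ge0}\mathcal G_j^{1/2}=\infty.$$
The same holds at $-\infty$. Thus $q\in\mathcal X_0$ almost surely. ∎

Identities of the type (2)–(3) for the means of Weyl functions are standard in the theory of ergodic Schrödinger operators; see [6, 12].
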